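# The McKay correspondence for hyperkähler varieties of Kummer type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any projective hyperkähler variety deformation equivalent to a generalised Kummer variety of dimension $2n-2$. We prove that a twisted derived category of $X$ is the quotient of a noncommutative abelian variety by the symmetric group $S_n$. The enveloping category of this noncommutative variety is a twisted derived category of an ordinary abelian variety, isogenous to a power of the intermediate Jacobian of $X$. This extends the Bridgeland–King–Reid–Haiman equivalence from generalised Kummer varieties to all their projective deformations.

## 1. Introduction

Bridgeland, King and Reid [BKR] and Haiman [Ha] identified the derived category of the Hilbert scheme of $n$ points on a surface with that of the $n$-th symmetric quotient stack. Gyenge, Koppensteiner and Logvinenko [GKL] developed the orbifold side of this picture for noncommutative input. They work with semi-direct products $\mathcal N\rtimes G$ of DG categories, and construct a categorical Heisenberg action on the symmetric powers $\mathcal V^{\otimes n}\rtimes S_n$. This raises the question of which ordinary varieties stand on the other side of such noncommutative orbifolds.

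We study this question for the reduced symmetric powers of abelian surfaces. Let $A$ be an abelian surface, let $n\geq3$, and put
$$N=\ker(A^n\xrightarrow{\ \Sigma\ }A).$$
The fibres over $0$ of $A^{[n]}\to A$ and $[A^n/S_n]\to A$ are the generalised Kummer variety $K=K(A)$ and the orbifold $[N/S_n]$. The McKay correspondence restricts to an equivalence
$$\Psi\colon D([N/S_n])\xrightarrow{\ \sim\ }D(K),\tag{1.1}$$
see [Me].

A hyperkähler manifold deformation equivalent to $K$ is said to be of *Kummer type*. Polarised ones have four moduli, and abelian surfaces account for only three. A very general one has Picard number one, so it is not a resolution of any singular variety. Nevertheless, (1.1) survives.

**Theorem (Summary of the main results).** *Every projective variety of Kummer type is twisted derived equivalent to the $S_n$-orbifold of a noncommutative abelian variety.*

### 1.1. Main results

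For an abelian variety $N$, Orlov [Or] identified the category $D(N\times N)$ of endofunctors of $D(N)$ with $D(N\times\widehat N)$. We take this kind of property as a definition.

**Definition.** A *noncommutative abelian variety of dimension $d$* is a smooth and proper DG category $\mathcal N$ such that $\mathcal N^{\mathrm{op}}\otimes\mathcal N$ is Morita equivalent to $D(B,\beta)$, for some abelian variety $B$ of dimension $2d$ and some $\beta\in\operatorname{Br}(B)$.

Such a category is $d$-Calabi–Yau, and its Hochschild cohomology is an exterior algebra (Lemma 2.2). Write $\mathfrak h$ for the $(n-1)$-dimensional reflection representation of $S_n$. Write $J(X)$ for the third intermediate Jacobian of $X$. For projective $X$ of Kummer type it is an abelian fourfold of Weil type [OG, M2].

**Theorem 1** (Theorems 6.2 and 7.3). *Let $X$ be a projective variety of Kummer type of dimension $2n-2\geq4$. There are a class $\alpha\in\operatorname{Br}(X)$, a noncommutative abelian variety $\mathcal N$ of dimension $2n-2$ with an action of $S_n$, and a Morita equivalence*
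$$D(X,\alpha)\simeq\mathcal N\rtimes S_n .$$
*The abelian variety $B$ attached to $\mathcal N$ is isogenous to $J(X)^{n-1}$, and $HH^*(\mathcal N)\cong\Lambda^*(\mathfrak h_{\mathbb C}^{\oplus4})$ as algebras with an $S_n$-action.*

There is no assumption on the polarisation, the Picard number or the birational model. Tensoring the equivalence with its opposite gives a statement about ordinary varieties.

**Corollary 2.** *The group $S_n\times S_n$ acts on $D(B,\beta)$, and*
$$D(X\times X,\ \alpha^{-1}\boxtimes\alpha)\simeq D(B,\beta)\rtimes(S_n\times S_n).$$

When the Picard number takes its maximal value five, the orbifold can be chosen commutative.

**Theorem 3** (Theorem 7.3). *If $X$ has Picard number five, then $D(X,\alpha)\simeq D([N/S_n],\gamma)$ for some abelian surface $A$ and some Brauer classes $\alpha$ and $\gamma$.*

### 1.2. Relation to earlier results

For varieties of $K3^{[n]}$-type, Zhang [Zh] predicted that a twisted derived category is the symmetric power of a K3 category, and proved this for moduli spaces on K3 surfaces. Kemboi and Segal [KS] treated Fano varieties of lines on cubic fourfolds.

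For Kummer type, Bayer, Perry, Pertusi and Zhao realise general members of certain families through moduli of objects on noncommutative abelian surfaces; see the surveys [BMS, Pe]. Derived equivalences between varieties of Kummer type are studied in [Mag, DWZ]. We know of no earlier orbifold description of the derived category of a general variety of Kummer type.

Several ideas in the proof come from elsewhere.

- Markman and Mehrotra [MM] deform a category by deforming a comonad on a hyperkähler manifold. They spread the result using Verbitsky's ergodicity theorem [V3].
- The combination of Orlov's equivalence, spin-invariant Chern characters and semiregularity is due to Markman [M4].
- Theorem 3.1 is a variant of the semiregularity theorem of Buchweitz–Flenner [BF1] and Pridham [Pr]. Its Chern–Weil proof is in the spirit of [BLM].
- Section 7 follows the method of hyperholomorphic kernels of [M3, KK, MSYZ]. We claim no novelty for that method.

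### 1.3. The construction

The orbifold $[N/S_n]$ has a six-dimensional space of noncommutative deformations induced from $N$. Under $\Psi$, these miss the deformation of $K$ that destroys the exceptional divisor. We compose $\Psi$ with an autoequivalence of $D(K)$ after which they contain all five commutative deformations of $K$, each coupled with a twist.

We do not deform $D(N)$ directly. Orlov's equivalence followed by induction gives a functor
$$\mathsf M\colon D(N\times\widehat N)\to D(K\times K),$$
whose source and target both deform as complex manifolds. We show that its kernel is semiregular and deforms with them. The deformed kernel determines an action of $\operatorname{Rep}(S_n)$ on $D(X,\alpha)$, and $\mathcal N$ is the de-equivariantisation of this action. Ergodicity and algebraisation then reach all $X$ of Picard number at most four. The remaining varieties are reached along twistor lines.

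### 1.4. Further questions and remarks

Our class $\alpha$ depends on choices, and we do not determine which Brauer classes can occur. For Picard number at most four, the proof bounds its order in terms of $n$ alone.

We also do not show that $\mathcal N$ is built from a noncommutative abelian surface $\mathcal V$ in the way that $N$ is built from $A$. Such a description would relate $D(X,\alpha)$ to the categorical Fock space of $\mathcal V$ in [GKL].

### 1.5. Structure of the paper

Section 2 contains preliminaries, and Section 3 proves the deformation theorem. Section 4 introduces McKay data and shows that they yield Theorem 1. Section 5 constructs such a datum on $K$. Sections 6 and 7 treat non-maximal and maximal Picard number.

### 1.6. Notation

We work over $\mathbb C$ and put $d=2n-2$. The symbol $D(Z,\alpha)$ denotes the DG category of twisted perfect complexes. DG categories are taken up to Morita equivalence. Functors are identified with their kernels, and Ext groups between functors are those between kernels. Adjoints are written $\mathsf F^L$ and $\mathsf F^R$. The transform $\mathsf F_*$ on cohomology is defined by the Mukai vector of the kernel. Cohomology has rational coefficients unless stated otherwise, and $s_v$ is the reflection in a vector $v$.

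## 2. Preliminaries

### 2.1. Twists and families of kernels

A *twist* is a gerbe banded by a finite group of roots of unity. Its cocycle is locally constant, so twisted bundles have connections, Atiyah classes and Chern characters. If $b=c_1(\mathcal L)/m$, the gerbe of $m$-th roots of $\mathcal L$ carries a twisted line bundle $\mathcal O(b)$ with Chern character $e^b$. When an involution $\iota$ acts, we take twists on the quotient stack, and we take $\mathcal L$ linearised. On projective varieties we identify analytic and algebraic twisted complexes by GAGA.

Our families are smooth and proper, over either a complex manifold or a smooth variety. The word *nearby* refers to a classical neighbourhood in the first case and an étale neighbourhood in the second. A twist on one fibre extends nearby. Compositions and adjoints of kernels commute with passage to fibres.

Call a pair $(E,E')$ of $\iota$-equivariant twisted complexes *rigid* if $\operatorname{Ext}^{<0}(E,E')=0$, and $\iota$ acts by $1$ on $\operatorname{Hom}(E,E')$ and by $-1$ on $\operatorname{Ext}^1(E,E')$. Call $E$ rigid if $(E,E)$ is.

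**Lemma 2.1.** *Suppose that two families of equivariant complexes form a rigid pair at one point. Then they do so nearby, and their Hom spaces form a vector bundle. In particular, morphisms and isomorphisms at that point extend nearby.*

*Proof.* The relative Hom complex is perfect and splits into eigenspaces $C^+\oplus C^-$. At the given point, $C^-$ has no cohomology in degrees $\leq0$, and $C^+$ has none in negative degrees or in degree $1$. Minimal free models therefore have no terms in these degrees. This gives the first assertions. Being an isomorphism is an open condition by properness. ∎

### 2.2. Group actions

Let $G$ be finite. Given an action of $\operatorname{Rep}(G)$ on a DG category $\mathcal D$, let $\mathcal N$ be the category of perfect modules over the algebra of functions $\mathcal O(G)$. Then $G$ acts on $\mathcal N$, and
$$\mathcal D\simeq\mathcal N\rtimes G.\tag{2.1}$$
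This is the 1-affineness of $BG$ [Ga]. We rectify the action so that the semi-direct product has its meaning in [GKL].

Now let $G$ be a finite group of automorphisms of an abelian variety $Y$, preserving a symplectic form. Let $\operatorname{Ind}\colon D(Y)\to D([Y/G])$ be induction. There is a $G$-graded algebra
$$\mathbb E=\operatorname{Ext}^*(\operatorname{Ind},\operatorname{Ind})=\bigoplus_{g\in G}\mathbb E_g,\qquad \mathbb E_g=\operatorname{Ext}^*_{Y\times Y}(\mathcal O_\Delta,\mathcal O_{\Gamma_g}).$$
The orbifold HKR theorem [ACH] gives the following description, with $c_g=\operatorname{codim}Y^g$.

- **(E1)** $\mathbb E_1=\Lambda^*W$, where $W=H^1(\mathcal O_Y)\oplus H^0(T_Y)$.
- **(E2)** $\mathbb E_g\cong H^*(Y^g,\Lambda^*T_{Y^g})[-c_g]$. It lies in degrees between $c_g$ and $2\dim Y-c_g$.
- **(E3)** If $Y^g$ is connected, $\mathbb E_g$ is generated over $\mathbb E_1$ by a class $u_g$ of degree $c_g$, which is annihilated by $(1-g)W$. The symplectic form normalises these classes so that $G$ permutes them.
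- **(E4)** $\operatorname{Ext}^*(\rho\otimes-,\rho'\otimes-)=(\mathbb E\otimes\operatorname{Hom}(\rho,\rho'))^G$ for representations $\rho,\rho'$. In particular, $HH^*([Y/G])=\mathbb E^G$.

### 2.3. Noncommutative abelian varieties

**Lemma 2.2.** *A noncommutative abelian variety $\mathcal N$ of dimension $d$ has Serre functor $[d]$. The algebra $HH^*(\mathcal N)$ is exterior on $2d$ generators of degree one.*

*Proof.* Hochschild homology is insensitive to twisting [CW]. By Calabi–Yau duality, $HH^*(B,\beta)$ thus has dimension $2^{4d}$. Its multiplicative local-to-global spectral sequence therefore degenerates, and it is exterior on $4d$ generators of degree one. It also equals $HH^*(\mathcal N)^{\otimes2}$. Hence $HH^*(\mathcal N)$ is connected, is generated by $2d$ elements of degree one, and has dimension $2^{2d}$.

The Serre functors satisfy $S_{\mathcal N^{\rm op}}\boxtimes S_{\mathcal N}\cong[2d]$. Evaluate the first factor on a nonzero object and pair it with a generator. This gives $S_{\mathcal N}\otimes C\cong\operatorname{id}\otimes C'$ for nonzero finite-dimensional graded spaces $C,C'$. Both $S_{\mathcal N}$ and $\operatorname{id}$ are indecomposable. By Krull–Schmidt, $S_{\mathcal N}\cong[k]$ for some $k$, and then $2k=2d$. ∎

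### 2.4. Manifolds of Kummer type

For $X$ of Kummer type, $H^2(X,\mathbb Z)$ is isometric to
$$L=U^{3}\oplus\mathbb Z\delta,\qquad \delta^2=-2n.$$
For $X=K$, the summand $U^3=H^2(A,\mathbb Z)$ is pulled back from $N/S_n$, and $2\delta$ is the class of the exceptional divisor.

Put $\widetilde H(X)=\mathbb Q\mathbf 1\oplus H^2(X)\oplus\mathbb Q\mathbf p$, with $\mathbf 1,\mathbf p$ isotropic and orthogonal to $H^2(X)$, and $(\mathbf 1,\mathbf p)=-1$. For $\lambda\in H^2(X)$ define operators
$$E_\lambda\colon\ \mathbf 1\mapsto\lambda,\quad\mu\mapsto(\lambda,\mu)\mathbf p,\quad\mathbf p\mapsto0,$$
$$F_\lambda\colon\ \mathbf p\mapsto\lambda,\quad\mu\mapsto(\lambda,\mu)\mathbf 1,\quad\mathbf 1\mapsto0.$$
We write $e^\lambda=\exp E_\lambda$. We use the following results.

**(K1)** [LL, V1] The Lie algebra $\mathfrak g(X)=\mathfrak{so}(\widetilde H(X))$ acts on $H^*(X)$, with $E_\lambda$ acting by cup product. The subalgebra $\mathfrak s(X)=\mathfrak{so}(H^2(X))$ acts by derivations and kills the Todd class. The action is invariant under parallel transport. The Weil operator $w$, equal to $i(p-q)$ on $H^{p,q}$, lies in $\mathfrak s(X)_{\mathbb R}$.

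**(K2)** [GS, M2] The space $H^3(X)$ is the eight-dimensional spin representation of $\mathfrak s(X)$, and $h^{3,0}=0$. The variety $J(K(A))$ is isogenous to $A^2$.

**(K3)** [Ta, Theorem A and its proof] For projective $X$, the space $HH^2(X)$ acts on $HH_*(X)=H^*(X,\mathbb C)$ through an embedding into $\mathfrak g(X)_{\mathbb C}$. Autoequivalences normalise $\mathfrak g(X)$.

**(K4)** [M1, M2] Fix a component $\mathfrak M$ of the moduli space of marked manifolds, containing a generalised Kummer variety with its standard marking. Two points of $\mathfrak M$ with the same period and a common Kähler class coincide. The monodromy group, which acts on $\mathfrak M$, has finite index in $O(L)$. It contains $s_\delta$ and all Eichler transvections.

We view periods as oriented positive planes in $L_{\mathbb R}$.

## 3. Deformations of semiregular complexes

A twisted perfect complex $E_0$ on $Z$ is *semiregular* if the map
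$$\sigma\colon\operatorname{Ext}^2(E_0,E_0)\to\bigoplus_{q\geq0}H^{q+2}(Z,\Omega^q),\qquad\xi\mapsto\big(\operatorname{tr}(\xi\cdot\mathrm{At}^q)\big)_q$$
is injective. Tensoring by a twisted line bundle changes $\sigma$ by a triangular automorphism, so it preserves semiregularity.

We need a semiregularity theorem that is analytic, twisted and equivariant at once, so we include a proof.

**Theorem 3.1.** *Let $Z$ be smooth and projective with an involution $\iota$. Let $Z_t$ be a deformation given by $\iota$-invariant Beltrami differentials $\mu(t)$, holomorphic in a parameter $t$ in a ball, with $\mu(0)=0$. Let $E_0$ be a semiregular equivariant twisted perfect complex on $Z$. Suppose that $\operatorname{ch}_k(E_0)$ has type $(k,k)$ on $Z_t$ for all $k$ and $t$. Then $E_0$ extends to an equivariant twisted perfect complex on the total space over a smaller ball.*

*Proof.* Represent $E_0$ by a bounded complex $(E,d_E)$ of equivariant twisted vector bundles. Choose invariant metrics, let $\nabla$ be the Chern connection, and put $\mathbb A_0=d_E+\nabla$. The elliptic complex
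$$\mathcal C=\mathcal A^{0,*}(Z,\mathcal End\,E),\qquad D=[d_E+\bar\partial,-]$$
computes $\operatorname{Ext}^*(E_0,E_0)$.

Let $\mathcal F_t$ be the ideal of forms generated by the $(1,0)$-forms of $Z_t$. It is closed under the exterior derivative. The projection $p_t$ onto $\mathcal A^{0,*}(Z)$ with kernel $\mathcal F_t$ is holomorphic in $t$. For $a\in\mathcal C^1$ set
$$o(t,a)=p_t\big((\mathbb A_0+a)^2\big)\in\mathcal C^2 .$$
Then $o(0,a)=Da+a^2$.

*Step 1: the Kuranishi equation.* Let $\mathbb G$ be the Green operator. By the implicit function theorem in a high Sobolev space, the equation
$$a+D^*\mathbb G\big(o(t,a)-Da\big)=0$$
has a unique small solution $a(t)$. It is holomorphic in $t$, it is invariant, and $a(0)=0$.

Put $o(t)=o(t,a(t))$. Since $a(t)$ lies in the image of $D^*$, the equation gives $D^*a(t)=0$ and $D^*o(t)=0$. For small $t$, the equation $DD^*a+D^*o(t,a)=0$ is elliptic, so $a(t)$ is smooth.

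*Step 2: the obstruction vanishes.* Suppose that $o(t)\not\equiv0$. On some line through the origin we have
$$o(t)=t^ko_k+O(t^{k+1}),\qquad k\geq1,\quad o_k\neq0.$$
Write $\Theta_t=(\mathbb A_0+a(t))^2=o(t)+\Theta'_t$, where $\Theta_t'$ has coefficients in $\mathcal F_t$. Applying $p_t$ to the Bianchi identity gives $p_t[\mathbb A_0+a(t),o(t)]=0$. The leading term is $Do_k=0$, so $o_k$ is harmonic.

Let $r=\dim Z$, and let $\eta_0$ be a harmonic form of type $(r-q,r-q-2)$. Extend it continuously to harmonic forms $\eta_t$ of the same type on the Kähler manifolds $Z_t$. The form $\operatorname{str}\Theta_t^{q+1}$ represents a multiple of $\operatorname{ch}_{q+1}(E_0)$, so its integral against $\eta_t$ vanishes. Moreover, $\mathcal F_t^{q+1}\wedge\eta_t=0$. Therefore
$$0=\int\operatorname{str}(\Theta_t^{q+1})\wedge\eta_t=(q+1)\,t^k\int\operatorname{str}(o_k\Theta_0^q)\wedge\eta_t+O(|t|^{k+1}).$$
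Divide by $t^k$ and let $t\to0$. The form $\Theta_0$ represents the Atiyah class. By Serre duality we obtain $\sigma[o_k]=0$. Semiregularity and harmonicity give $o_k=0$, a contradiction.

*Step 3: the total space.* There the curvature of $\mathbb A_0+a(t)$ is $\Theta_t+d_ta$. As $a$ is holomorphic in $t$, this lies in the ideal generated by $(1,0)$-forms. We thus obtain a flat antiholomorphic superconnection. Its Dolbeault complex is locally quasi-isomorphic to a bounded complex of holomorphic vector bundles [Bl; BSW, Chapter 5]. This is the required extension. ∎

## 4. McKay data

### 4.1. Definition and the associated orbifold

Let $X$ be of Kummer type with an involution $\iota$. Let $B$ be a complex torus of dimension $2d$, on which $\iota$ acts by $-1$. Let $\alpha$ and $\beta$ be twists on $X$ and $B$.

**Definition 4.1.** A *McKay datum* is an equivariant kernel
$$\mathsf M\colon D(B,\beta)\to D(X\times X,\alpha^{-1}\boxtimes\alpha)$$
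with the following properties. We view objects of the target as endofunctors of $D(X,\alpha)$, and put $R=\mathsf M(\mathcal O_0)$.

1. The kernel $R$ is rigid. There is a fully faithful monoidal functor $\rho\mapsto R_\rho$ from $\operatorname{Rep}(S_n)$ to equivariant endofunctors, sending $\mathcal O(S_n)$ to $R$. For irreducible $\rho\not\cong\mathfrak h_{\mathbb C}$ we have $\operatorname{Ext}^1(\operatorname{id},R_\rho)=0$.
2. The monad $\mathsf M\mathsf M^L$ is isomorphic to $E\mapsto R\circ E\circ R$, as an algebra in the homotopy category of equivariant kernels.
3. The kernel $\mathsf M$ is rigid, and the counit $\mathsf M^L\mathsf M\to\operatorname{id}$ has a section.

**Proposition 4.2.** *Given a McKay datum with $X$ and $B$ projective, there is a noncommutative abelian variety $\mathcal N$ with an $S_n$-action such that*
$$D(X,\alpha)\simeq\mathcal N\rtimes S_n,\qquad\mathcal N^{\rm op}\otimes\mathcal N\simeq D(B,\beta),\qquad HH^*(\mathcal N)\cong\Lambda^*(\mathfrak h_{\mathbb C}^{\oplus4}).$$

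*Proof.* Forget $\iota$. This does not change the Hom spaces between the $R_\rho$. These kernels have no negative extensions, so they span a monoidal $\infty$-subcategory with discrete mapping spaces. The functor in (1) is therefore a coherent action of $\operatorname{Rep}(S_n)$. Let $\mathcal N$ be the category of perfect $R$-modules. The first equivalence is (2.1).

The category $\mathcal N$ is generated by the free module on a generator of $D(X,\alpha)$, and it is proper. The algebra $R$ is separable, so the diagonal bimodule is a summand of the compact bimodule $R\circ R$. Hence $\mathcal N$ is smooth.

Pass to ind-completions. Modules over $\mathcal N^{\rm op}\otimes\mathcal N$ are modules over the monad $E\mapsto R\circ E\circ R$. By the Künneth formula, the powers of this monad have no negative extensions among them. So (2) is an isomorphism of coherent monads. The functor $\mathsf M$ preserves colimits, and it is conservative by (3). The Barr–Beck–Lurie theorem gives the second equivalence.

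Finally, separability gives an equivariant embedding
$$HH^1(\mathcal N)=\operatorname{Ext}^1_{R\text{-}R}(R,R)\hookrightarrow\operatorname{Ext}^1_{R\text{-}R}(R\circ R,R)=\bigoplus_\rho\rho^*\otimes\operatorname{Ext}^1(\operatorname{id},R_\rho).$$
Thus $HH^1(\mathcal N)$ is $\mathfrak h$-isotypic. Lemma 2.2 finishes the proof. ∎

### 4.2. McKay data in families

**Lemma 4.3.** *In a family of equivariant kernels, if one fibre is a McKay datum, then so are the nearby fibres.*

*Proof.* We use Lemma 2.1 throughout.

For (1), the endomorphisms of $R$ form a bundle of algebras with a semisimple fibre. Its idempotents lift nearby, which extends the summands $R_\rho$. The isomorphism $R_{\rm triv}\cong\operatorname{id}$ extends, and so do the decompositions of the $R_\rho\circ R_{\rho'}$. We get a family of solutions of the pentagon equation with the fusion rules of $S_n$. By Ocneanu rigidity [ENO], the gauge orbit of $\operatorname{Rep}(S_n)$ is open among all solutions. The orbit map is smooth, so the family is trivial nearby. The vanishing of $\operatorname{Ext}^1(\operatorname{id},R_\rho)$ is an open condition.

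For (2), the isomorphism of underlying kernels extends. We obtain a family of equivariant algebra structures on the regular representation of $G=S_n\times S_n$, starting at $\mathcal O(G)$. This algebra is semisimple, so nearby algebras are isomorphic to it. Their primitive idempotents are permuted by $G$ in the same way.

For (3), the manifolds $B$ and $X\times X$ have trivial canonical bundles and equal dimensions. Hence $\mathsf M^L\cong\mathsf M^R$, and the pair $(\operatorname{id},\mathsf M^L\mathsf M)$ is rigid. The section extends, and its composite with the counit stays invertible. ∎

**Definition 4.4.** A projective $X$ is *good* if it carries a McKay datum satisfying the following conditions.

- (a) The involution $\iota$ acts trivially on $H^2(X)$.
- (b) There is an isomorphism of Hodge structures $H^1(B)\cong H^3(X)(1)^{\oplus(n-1)}$ such that the resulting action of $\mathfrak s(X)$ on $H^*(B\times X\times X)$ kills $\operatorname{ch}(\mathsf M)$.
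- (c) The kernel $\mathsf M$ is semiregular.

By (b), $B$ is isogenous to $J(X)^{n-1}$, and in particular it is projective. By Proposition 4.2, Theorem 1 holds for every good $X$.

**Proposition 4.5.**

1. *All sufficiently small projective deformations of a good variety are good. They need not preserve a polarisation.*
2. *If one fibre of a smooth projective family over a smooth connected variety $S$ is good, then so are the fibres over a dense Zariski open subset.*

*Proof.* (1) By (a), $\iota$ acts trivially on $H^1(T_X)$. The Kuranishi family $X_t$, formed with an invariant metric, is therefore given by invariant Beltrami differentials. The lattice $H^1(B,\mathbb Z)\subset H^3(X_t)^{\oplus(n-1)}$ defines a holomorphic family of tori $B_t$.

The Weil operator of $B_t\times X_t\times X_t$ is the action of $w_t\in\mathfrak s(X)_{\mathbb R}$. By (b), $\operatorname{ch}(\mathsf M)$ remains a sum of Hodge classes. Theorem 3.1 extends $\mathsf M$, and Lemma 4.3 applies. Conditions (a) and (b) persist by parallel transport.

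For (c), the direct images of the sheaves of relative forms split locally into shifted vector bundles. Hence $\sigma$ comes from a morphism from the relative Hom complex to a vector bundle placed in degree two. Its injectivity on a fibre is the vanishing of one cohomology group of the cone, which is an open condition.

(2) Let $s$ be a point with good fibre. Over an étale neighbourhood of $s$, the involution and the twists extend. The torus $B$ extends to an abelian scheme, isogenous to a power of the relative intermediate Jacobian. By the proof of (1), $\mathsf M$ extends compatibly over all infinitesimal neighbourhoods of $s$.

The stack of equivariant twisted perfect complexes without negative self-extensions is algebraic and locally of finite type over the base [Li, TV]. Apply Artin approximation in a smooth chart of this stack. It gives an algebraic extension of $\mathsf M$ over an étale neighbourhood of $s$. After shrinking, all its fibres are good, by Lemma 4.3 and the argument above. The image of this neighbourhood in $S$ is Zariski open. ∎

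## 5. The McKay datum of a generalised Kummer variety

Fix an abelian surface $A$ with a primitive polarisation $h$. In this section we prove that $K=K(A)$ is good.

### 5.1. Induction on cohomology

Let $V=H^1(A)\oplus H_1(A)$ with its natural quadratic form, and put $\mathfrak a=\mathfrak{so}(V)$. The invariant form on $\mathfrak h$ identifies $H^1(N)\oplus H_1(N)$ with $V\otimes\mathfrak h$. This space acts on $H^*(N)$ by wedge product and contraction. Hence $\mathfrak a\subset\mathfrak{so}(V\otimes\mathfrak h)$ acts on $H^*(N)$ by the spin representation. This action preserves the Mukai pairing.

The action on $H^{\rm ev}(A)=\delta^\perp\subset\widetilde H(K)$ gives the triality isomorphism
$$\mathfrak a\cong\mathfrak{so}(\delta^\perp)\subset\mathfrak g(K),$$
for which $V$ is a half-spin representation. We regard it as an inclusion. For $\lambda\in H^2(A)$, the element $E_\lambda$ acts on $H^*(N)$ by cup product with $\sum_i\operatorname{pr}_i^*\lambda$. The element $w\in\mathfrak a_{\mathbb R}$ acts as the Weil operator of $N$.

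Put $\mathsf P=\Psi\circ\operatorname{Ind}\colon D(N)\to D(K)$.

**Lemma 5.1.** *No nonzero element of $\mathfrak g(K)$ kills the image of $\mathsf P_*$. There is $b_0\in\operatorname{NS}(K)_{\mathbb Q}$ such that*
$$\mathsf P_*\circ x=(e^{b_0}xe^{-b_0})\circ\mathsf P_*\qquad\text{for all }x\in\mathfrak a.$$

*Proof.* The image contains the point class and the class $v=\mathsf P_*(1)$, which has rank $n!$. By the projection formula, $\mathsf P_*$ commutes with $E_\lambda$ for $\lambda\in H^2(A)$. So the image contains all $\lambda v$.

An element killing the point class has the form $y+E_\mu$ with $y\in\mathfrak s(K)$. If it kills all $\lambda v$, then the terms of degree two show that $y$ kills $H^2(A)$. Hence $y=0$. If it also kills $v$, then $\mu=0$. This proves the first claim.

Consider the Lie algebra of pairs $(x,x')\in\mathfrak a\times\mathfrak g(K)$ with $\mathsf P_*x=x'\mathsf P_*$. We have just shown that it injects into $\mathfrak a$. We claim that it surjects.

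Let $V^-\subset V_{\mathbb C}$ be the eigenspace of $w$ that lowers $p-q$. Then $HH^1(N)=V^-\otimes\mathfrak h$, and $HH^2(N)^{S_n}$ acts on $H^*(N,\mathbb C)$ as $\Lambda^2V^-\subset\mathfrak a_{\mathbb C}$. By (E4), every $\xi\in HH^2(N)^{S_n}$ has a partner $\xi'\in HH^2(K)$ with $\mathsf P\xi=\xi'\mathsf P$. Such a pair is intertwined by $\mathsf P_*$ [AT, Proposition 6.1]. By (K3), the complexified image of our Lie algebra contains $\Lambda^2V^-$. It also contains the complex conjugate, and these two subspaces generate $\mathfrak a_{\mathbb C}$.

We obtain an embedding $j\colon\mathfrak a\to\mathfrak g(K)$ with $j(E_\lambda)=E_\lambda$ and $j(w)=w$. A nontrivial nine-dimensional representation of $\mathfrak{so}_8$ splits as $8+1$. So $j(\mathfrak a)$ is the stabiliser of a non-isotropic rational vector. This vector is killed by all $E_\lambda$ with $\lambda\in H^2(A)$, so it is proportional to $e^{c\delta}\delta$ for some $c\in\mathbb Q$.

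Thus $j'=\operatorname{Ad}(e^{-c\delta})\circ j$ is an automorphism of $\mathfrak a=\mathfrak a_{-2}\oplus\mathfrak a_0\oplus\mathfrak a_2$ which fixes $\mathfrak a_2=\{E_\lambda\}$ pointwise. The subalgebra $\mathfrak a_2$ is its own centraliser. After composing $j'$ with some $\operatorname{Ad}(e^\lambda)$, it therefore fixes the grading element too. It then fixes $\mathfrak a_0$, which acts faithfully on $\mathfrak a_2$. It also fixes $\mathfrak a_{-2}$, which is dual to $\mathfrak a_2$ under the Killing form.

Hence $j=\operatorname{Ad}(e^{b_0})$ for some $b_0\in H^2(K)$. The equality $j(w)=w$ shows that $b_0$ has type $(1,1)$. ∎

### 5.2. A change of equivalence

Let $\widehat{\mathcal L}$ be an ample line bundle on $\widehat N$, linearised for $S_n\times\{\pm1\}$, whose class is a multiple of the polarisation dual to $\sum_i\operatorname{pr}_i^*h$. Conjugating $-\otimes\widehat{\mathcal L}$ by the Fourier transform gives an equivariant autoequivalence $\mathsf U$ of $D(N)$.

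The Fourier transform turns cup product with $c_1(\widehat{\mathcal L})$ into a multiple of the Lefschetz dual of $E_h$. So
$$\mathsf U_*=\exp F_\nu,\qquad 0\neq\nu\in\mathbb Qh .$$
Through (1.1), $\mathsf U$ induces an autoequivalence $\mathsf U_K$ of $D(K)$ with $\mathsf U_K\mathsf P\cong\mathsf P\mathsf U$.

**Lemma 5.2.** *The autoequivalence $\mathsf U_K$ acts on $\mathfrak g(K)$ as conjugation by*
$$e^{b_0}\circ\exp(F_\nu)\circ s_\delta^{\,\epsilon}\circ e^{-b_0},\qquad\epsilon\in\{0,1\}.$$
*Twisting the linearisation by the sign character changes $\epsilon$.*

*Proof.* By (K3), $\mathsf U_K$ acts by an automorphism. By both parts of Lemma 5.1, its restriction to $j(\mathfrak a)$ is as stated. The only nontrivial automorphism of $\mathfrak{so}_9$ fixing $\mathfrak{so}_8$ pointwise is conjugation by the reflection in the fixed vector. This gives the formula.

Tensoring with the sign character fixes $j(\mathfrak a)$. It acts by $-1$ on the class $\sum_\tau u_\tau\in HH^2(K)$, where $\tau$ runs over the transpositions. So it acts nontrivially on $\mathfrak g(K)$. ∎

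**Lemma 5.3.** *There are $b\in\operatorname{NS}(K)_{\mathbb Q}$ and an embedding $\kappa\colon\mathfrak s(K)\to\mathfrak a$ such that the functor*
$$\mathsf F=\mathcal O(-b)\otimes\mathsf U_K\big(\mathcal O(\delta)\otimes\mathsf P(-)\big)\colon D(N)\to D(K,\alpha)$$
*satisfies $\mathsf F_*\kappa(x)=x\mathsf F_*$ for all $x\in\mathfrak s(K)$. Here $\alpha$ is the twist of $\mathcal O(-b)$. Moreover, $\kappa(w)=w$, and $\kappa$ makes $V$ the spin representation of $\mathfrak s(K)$.*

*Proof.* Before tensoring by $\mathcal O(-b)$, the functor intertwines $x\in\mathfrak a$ with $gxg^{-1}$, where
$$g=e^{b_0}\exp(F_\nu)\,s_\delta^{\,\epsilon}\,e^{\delta}.$$
We have $e^\delta\delta=\delta-2n\mathbf p$. So the coefficient of $\mathbf 1$ in $g\delta$ is $-n\nu^2$, which is nonzero. Hence
$$g\delta=e^b(r\mathbf 1+s\mathbf p)$$
for some $b\in H^2(K)$ and $r,s\in\mathbb Q$. The class $b$ has type $(1,1)$, because $g$ is a Hodge isometry.

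The algebra $g\mathfrak ag^{-1}$ is the stabiliser of $g\delta$, so it contains $e^b\mathfrak s(K)e^{-b}$. Put $\kappa=\operatorname{Ad}(g^{-1}e^b)$. The intertwining relation and the equality $\kappa(w)=w$ follow.

The image of $\kappa$ is the stabiliser of a non-isotropic vector of $\delta^\perp$. A half-spin representation restricts to the spin representation of such a stabiliser. ∎

### 5.3. The kernel

Put $B=N\times\widehat N$, and let $\mathcal P$ be the Poincaré bundle on it. Orlov's equivalence [Or]
$$\Omega\colon D(B)\xrightarrow{\sim}D(N\times N)$$
sends the point $(a,\mathcal L)$ to the kernel of $\mathcal L\otimes t_{a*}(-)$.

We view the Chern character of $\Omega$ as an element of the superalgebra $H^*(B)\otimes\operatorname{End}H^*(N)$. Let $\varepsilon_i$ and $\partial_i$ be the wedge and contraction operators for a basis of $H^1(N)$. For suitable bases $x_i$ of $H^1(N)$ and $y_i$ of $H^1(\widehat N)$, translation contributes $\exp\sum x_i\partial_i$, and tensor product contributes $\exp\sum y_i\varepsilon_i$. The commutator of the two exponents is the central element $\pm c_1(\mathcal P)$. Therefore, for one of the classes $b'=\pm c_1(\mathcal P)/2$,
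$$e^{b'}\operatorname{ch}(\Omega)=\exp\vartheta,\qquad\vartheta=\sum_i(x_i\partial_i+y_i\varepsilon_i).\tag{5.1}$$
Define $\mathsf M\colon D(B,\beta)\to D(K\times K,\alpha^{-1}\boxtimes\alpha)$ by
$$\mathsf M(E)=\mathsf F\circ\Omega\big(E\otimes\mathcal O(b')\big)\circ\mathsf F^R ,$$
where $\beta$ is the twist of $\mathcal O(-b')$. Let $\iota$ be induced by $-1$ on $A$. All the functors above are $\iota$-equivariant.

**Theorem 5.4.** *The kernel $\mathsf M$ makes $K$ good.*

*Proof.* Put $Y=N\times N$ and $G=S_n\times S_n$. Up to equivalences of its source and target, $\mathsf M$ is the functor $\operatorname{Ind}\colon D(Y)\to D([Y/G])$.

*The McKay conditions.* Let $R_\rho$ correspond to $\rho\otimes-$ on $[N/S_n]$. Then $R=\mathsf F\mathsf F^R$ corresponds to $\mathcal O(S_n)\otimes-$. Nontrivial group elements have $c_g\geq2$, so in degrees at most one only $\mathbb E_1$ contributes. The involution acts by $-1$ on $W$, and $HH^1(N)\cong\mathfrak h_{\mathbb C}^{\oplus 4}$. Thus (E1)–(E4) give condition (1) of Definition 4.1 and the rigidity of $\mathsf M$.

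The monad $\operatorname{Ind}\operatorname{Res}$ is $\mathcal O(G)\otimes-$, which is condition (2). The counit $\operatorname{Res}\operatorname{Ind}\to\operatorname{id}$ is the projection onto a summand, which gives (3).

*Conditions (a) and (b).* Condition (a) is clear. The nondegenerate tensor $\vartheta$ identifies $H^1(B)$ with $(V\otimes\mathfrak h)^*$, compatibly with Weil operators. Let $\mathfrak a$ act on $H^*(B)$ by derivations through this identification. Then $\vartheta$ is $\mathfrak a$-invariant, and so is $\exp\vartheta$.

Restrict this action to $\mathfrak s(K)$ along $\kappa$. By (K2) and Lemma 5.3, $V$ and $H^3(K)$ are isomorphic representations over $\mathbb C$, hence over $\mathbb Q$. This gives
$$H^1(B)\cong H^3(K)(1)^{\oplus(n-1)},$$
which respects Hodge structures since $\kappa(w)=w$.

The map $\mathsf F_*$ is $\mathfrak s(K)$-equivariant. So is its adjoint $\mathsf F^R_*$ for the Mukai pairings. By (5.1), the class of $\mathsf M$ in $H^*(B)\otimes\operatorname{End}H^*(K)$ is $\mathsf F_*\exp(\vartheta)\mathsf F^R_*$, and it is invariant. Poincaré duality and the Todd class are invariant, so $\operatorname{ch}(\mathsf M)$ is invariant as well.

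*Condition (c).* We may remove the twisted line bundles. The variety $Z=B\times K\times K$ has dimension $4d$ and trivial canonical bundle. Under HKR, the evaluation map
$$\operatorname{ev}\colon HH^*(Z)\to\operatorname{Ext}^*(\mathsf M,\mathsf M)=\mathbb E$$
is contraction with the exponential of the Atiyah class [BF2]. By Serre duality, $\ker\sigma$ is the orthogonal of $\operatorname{ev}(HH^{4d-2}(Z))$ under the perfect Yoneda pairing
$$\mathbb E^2\times\mathbb E^{4d-2}\to\mathbb E^{4d}=\mathbb E_1^{4d}\cong\mathbb C .$$
By the Künneth formula and (E4), the image of $\operatorname{ev}$ is $\mathbb E^G\cdot\mathbb E_1$.

The elements with $c_g=2$ are the transpositions in either factor of $G$. Their fixed loci are connected because $n\geq3$. So an element of $\ker\sigma$ has the form
$$\xi=\xi_1+\sum_\tau m_\tau u_\tau,\qquad\xi_1\in\Lambda^2W,\quad m_\tau\in\mathbb C .$$
Pairing with $\mathbb E_1^{4d-2}$ gives $\xi_1=0$. Let $C$ be one of the two conjugacy classes of transpositions. Pair $\xi$ with $\big(\sum_{\tau\in C}u_\tau\big)\eta$ for $\eta\in\mathbb E_1^{4d-4}$. Only the products $u_\tau u_\tau$ contribute, and we obtain
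$$\sum_{\tau\in C}m_\tau u_\tau^2=0\quad\text{in }\Lambda^4W.\tag{5.2}$$

The class $u_\tau$ pairs nontrivially with $\mathbb E_\tau^{4d-2}=u_\tau\mathbb E_1^{4d-4}$. Hence $u_\tau^2\neq0$. By (E3), $u_\tau^2$ is annihilated by the four-dimensional space $(1-\tau)W=V^-\otimes a_\tau$, where $a_\tau\in\mathfrak h$ is a root for $\tau$. So it spans $\Lambda^4(V^-\otimes a_\tau)$.

The natural map
$$\Lambda^4(V^-\otimes\mathfrak h)\to\Lambda^4V^-\otimes\operatorname{Sym}^4\mathfrak h$$
sends $u_\tau^2$ to a nonzero multiple of $a_\tau^4$. The Laplacian sends $a_\tau^4$ to a nonzero multiple of $a_\tau^2$, and the $a_\tau^2$ form a basis of $\operatorname{Sym}^2\mathfrak h$. Thus (5.2) forces all $m_\tau$ to vanish, and $\xi=0$. ∎

## 6. Non-maximal Picard number

Let $\mathbf G=SO^0(L_{\mathbb R})$, and let $\Gamma$ be its intersection with the monodromy group. Verbitsky's classification of orbit closures [V3] says the following about a period $P$.

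- If $P$ contains no nonzero rational vector, then $\Gamma P$ is dense.
- If the rational vectors of $P$ span a line $\mathbb Qu$, then $\overline{\Gamma P}$ contains every period containing $u$.

The remaining case, in which $P$ is rational, is that of Picard number five.

We need a version of this for marked manifolds. The argument follows the erratum in [V3].

**Lemma 6.1.** *Let $X\in\mathfrak M$ be projective of Picard number at most four, with period $P$. Let $X_1\in\mathfrak M$ have period $P_1\in\overline{\Gamma P}$. Then $X$ is isomorphic to arbitrarily small deformations of $X_1$.*

*Proof.* Consider the classes $a+t$, where $a$ is real and ample, and $t\in H^{1,1}(X,\mathbb R)$ is orthogonal to $\operatorname{Pic}(X)$. Those of positive square are Kähler, since they are positive on all curves [Bo]. The classes $a+t$ form an open set. By the assumption on the Picard number, this set contains isotropic vectors. So the Kähler cone contains a half-space of the hyperbolic space of $P^\perp$.

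Choose a unit vector $\omega$ inside this half-space. Let $\mathbf H=SO^0(P^\perp)\cong SO^0(1,4)$. For a nonempty open set of unipotent one-parameter subgroups $\mathbf U\subset\mathbf H$, the horocycle $\mathbf U\omega$ stays in the half-space.

By Ratner's theorem [Ra], $\overline{\Gamma\mathbf U}=\Gamma\mathbf L_{\mathbf U}$ for a closed connected subgroup $\mathbf L_{\mathbf U}\supset\mathbf U$, and only countably many such subgroups occur. The group $\mathbf H$ is generated by unipotents. So a closed subgroup not containing $\mathbf H$ contains only a nowhere dense set of the $\mathbf U$. By Baire's theorem, we can choose $\mathbf U$ in our open set with $\mathbf L_{\mathbf U}\supset\mathbf H$. Then $\overline{\Gamma\mathbf U}=\overline{\Gamma\mathbf H}$.

The stabiliser of $P$ is $SO(2)\times\mathbf H$, and $SO(2)$ is compact. So some element of $\overline{\Gamma\mathbf H}$ sends $P$ to $P_1$. Multiplying it on the right by an element of $\mathbf H$, we arrange that it sends $\omega$ to a Kähler class $\omega_1$ of $X_1$. Hence there are $\gamma_k\in\Gamma$ and Kähler classes $\omega_k\in\mathbf U\omega$ on $X$ with
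$$(\gamma_kP,\gamma_k\omega_k)\to(P_1,\omega_1).$$
For large $k$, the class $\gamma_k\omega_k$ is Kähler on the small deformation of $X_1$ with period $\gamma_kP$. By (K4), this deformation is isomorphic to $X$. ∎

**Theorem 6.2.** *Every projective $X$ of Kummer type and Picard number at most four is good. In particular, Theorem 1 holds for it.*

*Proof.* Mark $X$ so that it lies in $\mathfrak M$, and let $P$ be its period. Suppose first that $P$ contains no nonzero rational vector. Apply Lemma 6.1 with $X_1=K$. Then $X$ is good by Theorem 5.4 and Proposition 4.5(1).

Now suppose that $P$ contains a rational vector $u\neq0$. Choose a polarisation $a$ of $X$. Put $(X,a)$ in a polarised family over a smooth connected variety $S$ that is étale over the moduli stack. Locally, $S$ is an open subset of the period domain of $a^\perp$.

For a rational vector $u'$ of positive square in $a^\perp$, the periods containing $u'$ are
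$$[u'+iy],\qquad y\in\langle u',a\rangle^\perp_{\mathbb R},\quad y^2=u'^2 .$$
They form a totally real submanifold $T_{u'}$ of real dimension $4=\dim_{\mathbb C}S$. It is nowhere dense, and it is not locally contained in a proper analytic subset.

By Baire's theorem, some fibre has a period with no nonzero rational vector. That fibre is good by the first case. By Proposition 4.5(2), the fibres over a dense Zariski open subset are good. This subset meets $T_u$ near $[X]$. So there is a good $X_1\in\mathfrak M$ whose period contains $u$, and this period lies in $\overline{\Gamma P}$. Lemma 6.1 and Proposition 4.5(1) show that $X$ is good. ∎

## 7. Maximal Picard number

Rational periods have closed orbits, so they need a different argument. We deform the kernel of $\mathsf U_K$ along twistor lines.

### 7.1. A hyperholomorphic kernel

Keep the notation of Section 5. Choose the linearisation so that $\epsilon=1$, and put
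$$\varphi=-s_hs_\delta\in O(H^2(K)).$$
This Hodge isometry fixes $h$ and $\delta$.

**Lemma 7.1.** *After a shift and a twist by line bundles $\mathcal O(b_i)$ on the two factors, the kernel of $\mathsf U_K$ is a twisted vector bundle $\mathcal E$ with the following properties.*

1. *The class $\operatorname{ch}(\mathcal E)$ is killed by $(x,\varphi x\varphi^{-1})$ for all $x\in\mathfrak s(K)$.*
2. *For $\omega$ in a nonempty open set, $\omega$ and $\varphi\omega$ are Kähler, and $\mathcal E$ is slope stable for $(\omega,\varphi\omega)$.*

*Proof.* The Bruhat decomposition in $SL_2$ gives $\exp F_\nu=e^{\lambda}\,r\,e^{\lambda'}$ with $\lambda,\lambda'\in\mathbb Qh$. Here $r$ swaps the lines $\mathbb Q\mathbf 1$ and $\mathbb Q\mathbf p$, and acts on $H^2(K)$ by $s_h$. Together with Lemma 5.2, this gives (1) for suitable $b_i$.

Up to shift, the kernel $\mathcal U$ of $\mathsf U$ is the pullback of the Fourier transform of $\widehat{\mathcal L}$ along the difference map $N\times N\to N$. It is a simple vector bundle, and its pullback by an isogeny is a sum of copies of one line bundle [Mu]. It is therefore polystable and simple, hence slope stable, for every polarisation.

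The kernels of $\Psi$ and $\Psi^{-1}$ are the structure sheaf and the relative dualising sheaf of the universal cluster. Both are finite and flat over $K$. So the kernel $\mathcal E$ of $\Psi\mathsf U\Psi^{-1}$ is locally free.

Over the free locus of $S_n\times S_n$, the pullback of $\mathcal E$ to $N\times N$ is, up to the twist,
$$\bigoplus_{\tau\in S_n}(1\times\tau)^*\mathcal U.$$
The summands are permuted transitively, and they have distinct first Chern classes. For an invariant polarisation they are stable of the same slope. Hence every invariant subsheaf of intermediate rank has smaller slope.

The complement of the free locus has codimension two, and $h$ is pulled back from an ample class on $N/S_n$. It follows that $\mathcal E$ is slope stable for the nef class $(h,h)$. By integrality, the gap between its slope and that of its subsheaves of intermediate rank is bounded away from zero.

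Let $a=mh-\delta$ be ample. Degrees of subsheaves against mixed products of $(h,h)$ and $(a,a)$ are bounded above. So $\mathcal E$ is stable for $(h+ta,h+ta)$ when $t>0$ is small. The class $h+ta$ is fixed by $\varphi$, and stability is open in the Kähler cone. This proves (2). ∎

**Proposition 7.2.** *Let $X\in\mathfrak M$ be projective with period $P$. Let $h\in L$ have positive square and satisfy $(h,L)=\mathbb Z$. Let $\omega$ be a very general Kähler class on $X$. Then there is $X'\in\mathfrak M$ with period $s_hP$ on which $-s_h\omega$ is Kähler, and*
$$D(X,\alpha)\simeq D(X',\alpha')$$
*for Brauer classes which are exponentials of rational classes in $H^2$.*

*Proof.* By Eichler's criterion [GHS, Proposition 3.3], the transvections act transitively on vectors of divisibility one and given square. By (K4), we can therefore choose $A$ and a marking of $K(A)$ in $\mathfrak M$ for which $h$ is the primitive polarisation of $A$. Let $\delta_1$ be the image of $\delta$ under this marking, so that $\varphi=-s_hs_{\delta_1}$. We change the marking of $X$ by the monodromy operator $s_{\delta_1}$. It then suffices to prove the statement with $\varphi$ in place of $-s_h$.

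Consider two marked manifolds whose periods and Kähler classes correspond under $\varphi$, and give their product the diagonal hyperkähler structure. By Lemma 7.1(1), the parallel transport of $\operatorname{ch}(\mathcal E)$ is $SU(2)$-invariant, and its first component is zero.

By Verbitsky's theorem [V2], a stable bundle with this Chern character has a Hermite–Einstein connection that is integrable for every complex structure on the twistor line. The resulting bundles are stable. See [M3] for the twisted version. Moreover, the dimensions of the cohomology groups of a hyperholomorphic bundle are constant along the line [V2, Corollary 8.1].

When both factors have trivial Picard group, all classes in the positive cone are Kähler, and stability does not depend on the Kähler class. Any two points of $\mathfrak M$ with trivial Picard group are joined by a chain of twistor lines meeting at such points [V1]. The twistor line of a very general Kähler class contains such a point. Starting from Lemma 7.1(2), we can therefore transport $\mathcal E$ along a chain that ends at $(X,\omega)$ in the first factor. The second factor ends at the required $X'$. It is projective, because $\varphi$ is a rational Hodge isometry.

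The restrictions $\mathcal E_x$ to the second factor are hyperholomorphic. So the dimensions of $\operatorname{Ext}^i(\mathcal E_x,\mathcal E_{x'})$ do not change along the chain. At the start, $\mathcal E$ defines an equivalence. Thus $\operatorname{Hom}(\mathcal E_x,\mathcal E_x)=\mathbb C$, and $\operatorname{Ext}^*(\mathcal E_x,\mathcal E_{x'})=0$ for $x\neq x'$. By the twisted Bondal–Orlov criterion [Ca, Theorem 3.2.1], the final bundle defines an equivalence. This last step is the argument of [KK]. The twists are the parallel transports of those of the $\mathcal O(b_i)$. ∎

### 7.2. Reaching a generalised Kummer variety

**Theorem 7.3.** *Let $X$ be of Kummer type and Picard number five. Then $D(X,\alpha)\simeq D([N/S_n],\gamma)$ for some abelian surface $A$, some $\alpha$, and some twist $\gamma$ pulled back from $N/S_n$. Theorem 1 holds for $X$ with $\mathcal N=D(N,\gamma)$.*

*Proof.* Mark $X$ so that it lies in $\mathfrak M$, and let $P$ be its period.

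*Step 1: a hyperbolic plane.* Embed $L$ primitively in $U^4$. The orthogonal complement of $\operatorname{Pic}(X)$ in $U^4$ has rank three. An even lattice of rank three embeds primitively in $U^3$, and its primitive embedding in $U^4$ is unique up to isometry [Hu, Chapter 14, §1]. So $\operatorname{Pic}(X)$ contains isotropic vectors $f,f'$ with $(f,f')=1$.

*Step 2: the choice of $h$.* The affine quadric
$$\{e\in\operatorname{Pic}(X)_{\mathbb Q}:e^2=-2n\}$$
has the rational point $f-nf'$, so it satisfies weak approximation. We impose the following open conditions on $e$.

- At the real place, $e^\perp$ meets the Kähler cone of $X$, and $(\delta,e)<-2n$.
- At each prime $p$ dividing $2n$, the vector $e$ is close to $p^{-1}f-npf'$.

The first condition can be met. Take a Kähler class $\omega$ with $(\delta,\omega)\neq0$. The projection of $\delta$ to the negative definite space $\langle P,\omega\rangle^\perp\subset\operatorname{Pic}(X)_{\mathbb R}$ has square less than $-2n$. A positive multiple of this projection is a suitable $e$.

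Choose a rational $e$ satisfying all the conditions. Let $h\in L$ be a primitive vector proportional to $\delta-e$. It has positive square, since
$$(\delta-e)^2=-4n-2(\delta,e)>0.$$
For $p\mid2n$, the vector $h$ is congruent modulo $p$ to a unit multiple of $f$, so $p\nmid(h,f')$. The divisibility of a primitive vector of $L$ divides $2n$. Hence $(h,L)=\mathbb Z$. Finally, $s_h$ swaps $e$ and $\delta$.

*Step 3: the partner.* The period $s_hP$ is orthogonal to $\delta$. The period map for two-dimensional complex tori is surjective, so $s_hP$ is the period of some $K(A)\in\mathfrak M$ with its standard marking. The torus $A$ has maximal Picard number, so it is an abelian surface.

The image of the Kähler cone of $X$ under $-s_h$ is open and meets $\delta^\perp$. It therefore contains $a-t\delta$ for some ample class $a$ on $A$ and all small $t>0$. These classes are Kähler on $K(A)$. So we can choose a very general Kähler class $\omega$ on $X$ such that $-s_h\omega$ is Kähler on $K(A)$. Proposition 7.2 and (K4) give
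$$D(X,\alpha)\simeq D(K(A),\alpha').$$

*Step 4: the twisted McKay correspondence.* We have $H^2(K(A))=H^2(N/S_n)\oplus\mathbb Q\delta$, and $\delta$ is algebraic. So the Brauer class $\alpha'$ comes from a twist $\gamma$ on $N/S_n$. The equivalence (1.1) is linear over $N/S_n$, and it stays an equivalence after étale base change. It can therefore be twisted by $\gamma$:
$$D(K(A),\alpha')\simeq D([N/S_n],\gamma)\simeq D(N,\gamma)\rtimes S_n .$$

The category $\mathcal N=D(N,\gamma)$ is a noncommutative abelian variety with $B=N\times N$. We have $HH^1(\mathcal N)\cong H^1(\mathcal O_N)\oplus H^0(T_N)\cong\mathfrak h_{\mathbb C}^{\oplus4}$, and Lemma 2.2 determines $HH^*(\mathcal N)$.

The isometry $-s_h$ identifies $\mathfrak s(X)$ with $\mathfrak s(K(A))$ and matches their Weil operators. By (K2), $J(X)$ is isogenous to $J(K(A))$, and hence to $A^2$. So $B$ is isogenous to $J(X)^{n-1}$. ∎

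Theorems 6.2 and 7.3 together prove Theorem 1.
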